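\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\Gw{\Gamma_{\rm w}}
\def\Ga{\Gamma_{\rm ax}}
\def\Gi{\Gamma_{\rm in}}
\def\Go{\Gamma_{\rm out}}
\def\LL{\mathcal L}
\def\PP{\mathcal P}
\def\div{\mathop{\rm div}\nolimits}

\title[Separation behind a cylinder]{Boundary layer separation behind a cylinder in the steady Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1904, Prandtl argued that the boundary layer on a circular cylinder must leave the wall and change the outer flow by an amount that does not vanish with the viscosity. We prove this for steady, symmetric, uniformly bounded Navier--Stokes flows, with an attached layer prescribed at the shoulder of the cylinder. Every inviscid limit has a separated region of positive density at the rear stagnation point. In particular, no sequence of solutions converges to the potential flow in the weak-$*$ topology of $L^\infty$.
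\end{abstract}

\maketitle

\section{Introduction}
We study the steady 2D Navier--Stokes equations
\begin{align}
u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \div u=0
\label{eq:NS}
\end{align}
on the leeward side of the unit cylinder. In polar coordinates the domain is
\[
\Omega=\{1<r<R,\ 0<\theta<\pi/2\},
\]
with $R>1$ arbitrary. Its four closed sides are the wall $\Gw=\{r=1\}$, the symmetry axis $\Ga=\{y=0\}$, the outlet $\Go=\{r=R\}$, and the entrance $\Gi=\{x=0\}$. We write $u=\nabla^\perp\psi=(\partial_y\psi,-\partial_x\psi)$ and $\omega=\Delta\psi$. With this sign, an attached layer has positive vorticity. The outer flow is the potential flow
\[
u^E=\nabla^\perp\psi^E,\qquad \psi^E=(r-r^{-1})\sin\theta .
\]
Its speed at the wall, $2\sin\theta$, is the Euler trace considered by van Dommelen and Shen~\cite{VDS}, and it vanishes at the rear stagnation point $Z=(1,0)$.

As is customary in the steady theory, the boundary layer is given at the entrance. Let $\delta=\sqrt\nu$. Fix $f\in C^\infty([0,\infty))$ such that $f(0)=f'(0)=0$, $f''$ is nonincreasing, and $f(s)=s-\kappa$ for $s\geq\ell$, where $\kappa,\ell>0$. Thus $f'$ is a concave velocity profile rising from $0$ to $1$. Set $\psi^P=\delta f(\psi^E/\delta)$. The boundary conditions are
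\begin{align}
&\psi=\partial_n\psi=0 &&\mbox{on }\Gw, \label{eq:BC:1}\\
&\psi=\psi^E,\quad \omega=0 &&\mbox{on }\Ga\cup\Go, \label{eq:BC:2}\\
&\psi=\psi^P+\kappa\delta\eta(r),\quad \omega=\Delta\psi^P=\delta^{-1}f''(\psi^E/\delta)|u^E|^2 &&\mbox{on }\Gi. \label{eq:BC:3}
\end{align}
Here $\eta$ is smooth and nondecreasing, with $\eta=0$ near $1$ and $\eta=1$ near $R$. It restores the flux displaced by the layer. Condition \eqref{eq:BC:1} is the no-slip condition. The potential flow satisfies \eqref{eq:BC:2} exactly, and it is the only irrotational flow with the limiting boundary values of $\psi$.

Our aim is to show that the solutions of this problem separate from the cylinder on a scale independent of $\nu$.

\begin{remark}[\bf Separation is expected]
Prandtl's explanation~\cite{Prandtl} is that fluid slowed down by friction lacks the energy to reach the high pressure at $Z$. Computations such as~\cite{Fornberg} show a large eddy behind the cylinder, and formal descriptions of the separated flow are proposed in~\cite{Batchelor,Sychev,Smith}. We are not aware of an earlier proof that separation from a smooth wall survives in the inviscid limit.
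\end{remark}

By a solution we mean one with $\psi\in W^{4,q}(\Omega)$ for all $q<\infty$. Every weak solution has this regularity (cf.~Section~\ref{sec:apriori}). We denote by $B_\rho$ the disc of radius $\rho$ centered at $Z$.

\begin{theorem}[\bf Separation for Navier--Stokes]
\label{thm:main}
The problem \eqref{eq:NS}--\eqref{eq:BC:3} has a solution for every small $\nu>0$. If $\nu\to0$ along any sequence and $u^\nu$ are any solutions, then $u^\nu$ does not converge to $u^E$ weakly-$*$ in $L^\infty(\Omega)$.

More precisely, for every $V\geq 1$ there are $c,C>0$, depending only on $V,R,f,\eta$, such that the following hold whenever $\|u^\nu\|_{L^\infty}\leq V$ along the sequence.
\begin{itemize}
\item[(i)] $\liminf\|u^\nu-u^E\|_{L^1(\Omega)}\geq c$.
\item[(ii)] Let $\bar\psi$ be the uniform limit of a subsequence of $\psi^\nu$, and let $\PP$ be the component of $\{\bar\psi>0\}$ in $\overline\Omega$ which contains $(0,R)$. The limit flow is irrotational in $\PP\cap\Omega$. For each $0<\rho\leq c$, the separated region $\Omega\setminus\PP$ contains a disc of radius $c\rho$ lying in $B_\rho$.
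\item[(iii)] $\nu\|\nabla u^\nu\|_{L^2(\Omega)}^2\leq C\sqrt\nu$ for small $\nu$.
\end{itemize}
\end{theorem}

The set $\PP$ is the region occupied by the outer stream. No expansion of $u^\nu$ is assumed, and there is no restriction on the thickness of the layer, on reverse flow, or on the number and size of the eddies.

\begin{remark}[\bf Singularities of the Prandtl equations]
Finite time blowup for the unsteady Prandtl equations was proved by E and Engquist~\cite{EE} for a trivial outer flow, and by Kukavica, Vicol, and Wang~\cite{KVW} for the outer flow of the cylinder. Blowup profiles are studied in~\cite{CGIM,CGM}. For the steady Prandtl equations, Goldstein's singularity~\cite{Goldstein} was constructed by Dalibard and Masmoudi~\cite{DM}; see also~\cite{SWZ,DGIM}. These works, the closest in purpose to ours, show that the boundary layer approximation breaks down. They leave open whether the Navier--Stokes flow gets past the breakdown by means of thin bubbles or small vortices and still converges to $u^E$. Theorem~\ref{thm:main} excludes this for bounded steady flows.
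\end{remark}

\begin{remark}[\bf Inviscid limit]
Steady Prandtl expansions are valid for various attached layers~\cite{GVM,GI,IM}. The unsteady instabilities of~\cite{Grenier,GN} invalidate the expansion but are not known to change the limit, and~\cite{VY} bounds the possible size of such a change from above. Selection principles of Prandtl--Batchelor type (cf.~\cite{GXX}) constrain the vorticity of a steady limit, so they do not exclude $u^E$. By (iii), our limit fails although the dissipation tends to zero at the laminar rate. Thus Kato's criterion~\cite{Kato} has no analogue for bounded solutions of this problem. A wake of finite size with vanishing dissipation is what Batchelor proposed in~\cite{Batchelor}.
\end{remark}

\begin{remark}[\bf What is not proved]
We do not prove a uniform bound on the velocity. Hence convergence in $L^2$ along a sequence with $\|u^\nu\|_{L^\infty}\to\infty$ is not excluded. We do not locate the separation point. The proof uses the symmetry, the incoming layer, and the outlet condition, and it does not cover the full exterior problem or the unsteady one.
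\end{remark}

\begin{remark}[\bf Method of proof]
The loss of Bernoulli head obeys the equation of a temperature, with the dissipation as its source. To reach $Z$, the layer would have to dilute this loss over a flux much larger than $\sqrt\nu$. Small eddies could conceivably do so, by folding the streamlines. We show that the vorticity has one sign in the part of the layer which is connected to the outer stream through fluid of small head loss. This bounds the circulation there, and hence the mixing.

The maximum principle for the head is classical~\cite{GW}. The monotonicity of the head minus $\psi\omega$ along level curves of the vorticity is due to Amick~\cite{Amick}, and integration over level sets of the head is central in~\cite{KPR}. Following the head through the layer is the idea behind Stratford's empirical criterion~\cite{Stratford}. Lemma~\ref{lem:nondeg} plays the role of the nondegeneracy of a free boundary in~\cite{AC}.
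\end{remark}

Section~\ref{sec:proof} deduces the separation from two auxiliary lemmas. The first of them and the existence of solutions are proved in Section~\ref{sec:apriori}, and the second in Section~\ref{sec:entrance}.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}
A weakly-$*$ convergent sequence is bounded, so apart from existence it suffices to prove (i)--(iii). Throughout, $u$ is a solution with $|u|\leq V$ and $\nu$ is small. Constants depend only on $V,R,f,\eta$, and $o(1)$ refers to $\nu\to0$. The function $\psi$ belongs to $C^3(\overline\Omega)$ and is smooth away from the corners. We write $n$ for the outer normal and $\tau$ for the counterclockwise tangent, so that $n\cdot\nabla^\perp=\partial_\tau$. On each of $\Gi$ and $\Go$, the stream function is strictly monotone with range $[0,Q]$, where $Q=R-R^{-1}$. On these two sides we use the positive measure $d\psi=|u\cdot n|\,ds$.

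\subsection{The head loss}
Let $\sigma=\nu^{1/100}$. Let $P\in\Gi$ be the point where $\psi^E=2\ell\delta$, just outside the incoming layer, and let $P'=(0,R-\sigma\delta)$. The head loss is
\[
h=\mbox{const}-p-\tfrac12|u|^2,\qquad h(P)=0 .
\]
In terms of $h$, the momentum equation reads
\begin{align}
\nabla h=-\omega\nabla\psi-\nu\nabla^\perp\omega .
\label{eq:h}
\end{align}
With $\LL=u\cdot\nabla-\nu\Delta$, it implies
\begin{align}
\LL\omega=0,\qquad u\cdot\nabla h=-\nu\nabla\psi\cdot\nabla\omega,\qquad \LL h=\nu\omega^2 .
\label{eq:Lh}
\end{align}
In particular $\div(hu+\nu\omega\nabla\psi)=\nu\omega^2$. Since $\int_{\Gi}\omega\,ds\leq C$, integration gives
\begin{align}
D:=\nu\int_\Omega\omega^2=\int_{\Go}h\,d\psi-\int_{\Gi}h\,d\psi+O(\nu).
\label{eq:energy}
\end{align}
The two auxiliary lemmas are as follows.

\begin{lemma}
\label{lem:apriori}
We have
\begin{align}
\nu|\omega|\leq C,\qquad |h|\leq C\nu^{-1/200},\qquad D\leq\nu^{1/4},\qquad \nu\|\nabla u\|_{L^2}^2\leq C(D+\delta),
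\label{eq:rough}
\end{align}
and for every $\phi\in C^2(\overline\Omega)$,
\begin{align}
\Big|\int_{\partial\Omega}h\,\partial_\tau\phi\Big|\leq C\int_\Omega|\nabla^2\phi|+C\int_{\partial\Omega}|\nabla\phi| .
\label{eq:trace}
\end{align}
If $t>0$, $N\geq0$, and $|\omega|\leq N$ on $\partial\Omega\cap\{\psi\geq t/2\}$, then
\begin{align}
\big\|\nabla(|\omega|-N)_+\big\|_{L^2(\{\psi>t\})}\leq \frac Ct\Big(\frac D\nu\Big)^{1/2}.
\label{eq:cacc}
\end{align}
\end{lemma}

\begin{lemma}
\label{lem:entrance}
On the segment $[P,P']$ we have $|h|\leq\nu^2$. Moreover,
\[
\int_{\Gi}h\,d\psi=(\beta+o(1))\,\delta,\qquad \beta=2\int_0^\infty(1-f'^2)f'\,ds>0 .
\]
\end{lemma}

\subsection{Minimum principle}
For $m>0$, let $A_m$ be the component of $\{h<m\}$ in $\overline\Omega$ which contains $P$. These sets are relatively open and increase with $m$. Define
\[
m_0=\sup\big\{m\in(0,1]\colon A_m\cap(\Gw\cup\Ga)=\emptyset\big\},
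\]
with $m_0=0$ if there is no such $m$. Our main task is to bound $m_0$ from below independently of $\nu$. The wall may produce vorticity of either sign, but only one sign reaches $A_m$.

\begin{lemma}
\label{lem:min}
Let $0<m<m_0$. Then $\omega\geq0$ in $A_m$. Let $\Lambda$ be the boundary arc from $P$ through $(0,R)$ to $(R,0)$. Then $A_m\cap\Lambda$ is a subarc starting at $P$, and $h$ is nondecreasing along it.
\end{lemma}

\begin{proof}
Suppose that $\omega(z)<0$ for some $z\in A_m$. By Sard's theorem, $\omega|_\Omega$ has a regular value $-\eps\in(\omega(z),0)$ such that $h(z)+2\eps\max|\psi|<m$. The function $g=h-\eps\psi$ satisfies
\begin{align}
\nabla g=-(\omega+\eps)\nabla\psi-\nu\nabla^\perp\omega,\qquad \LL g=\nu\omega(\omega+\eps).
\label{eq:g}
\end{align}
Let $z'$ minimize $g$ over the compact set $\overline{A_m}\cap\{\omega\leq-\eps\}$. Then $h(z')<m$, so $z'\in A_m$. As $A_m$ misses $\Gw$ and $\omega\geq0$ on the other three sides, we have $z'\in\Omega$.

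If $\omega(z')<-\eps$, then $z'$ is an interior local minimum of $g$, although $\LL g(z')>0$. If $\omega(z')=-\eps$, then by \eqref{eq:g} the derivative of $g$ along the curve $\{\omega=-\eps\}$ is $\pm\nu|\nabla\omega|\neq0$. Both cases are impossible, which proves the first claim.

Since $\omega=0$ on $\Lambda$, it follows that $\partial_\tau h=\nu\partial_n\omega\leq0$ on $A_m\cap\Lambda$. The arc $\Lambda$ runs clockwise, so $h$ is nondecreasing on each component of $A_m\cap\Lambda$. A component not containing $P$ would start from the value $m$, and therefore cannot exist.
\end{proof}

We measure the width of the wake and its truncated head loss by
\[
\Psi(m)=\int_{\Go\setminus A_m}d\psi,\qquad S(m)=mQ-\int_{\Go\cap A_m}(m-h)\,d\psi .
\]
For all $0<m'<m$, the definition gives
\begin{align}
S(m)\leq mQ,\qquad S(m)\leq S(m')+(m-m')Q .
\label{eq:S:cont}
\end{align}
Let $m<m_0$. By Lemma~\ref{lem:min}, we have $\Go\cap A_m=\Go\cap\{\psi>\Psi(m)\}$ and $0\leq h<m$ on this arc. A point of the arc belongs to $A_\lambda$, $\lambda\leq m$, exactly when $h<\lambda$ there. Hence
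\begin{align}
S(m)=\int_0^m\Psi(\lambda)\,d\lambda,\qquad 0<m<m_0 .
\label{eq:S:Psi}
\end{align}

\subsection{Energy balance after contact}
If $A_m$ reaches the wall or the axis, the whole incoming head loss must have been diluted below the level $m$. We call $m$ \emph{regular} if it is a regular value of $h$ on $\Omega$ and on the four open sides, and is not a value of $h$ at a corner. Almost every $m$ is regular.

\begin{lemma}
\label{lem:contact}
If $m\in[\nu,1]$ is regular and $A_m$ meets $\Gw\cup\Ga$, then $S(m)\geq\beta\delta/2$.
\end{lemma}

\begin{proof}
The set $\{h=m\}$ is a finite disjoint union of smooth closed curves and of crosscuts transversal to $\partial\Omega$. Thus $A_m\cap(\Gw\cup\Ga)$ has finitely many components. Choose a point $b$ in the last one, in counterclockwise order. By Lemma~\ref{lem:entrance}, the point $P'$ also belongs to $A_m$. Let $\Gamma$ be the counterclockwise boundary arc from $b$ to $P'$, which contains $\Go$.

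Since $A_m$ is connected, each crosscut contained in $\partial A_m$ cuts off a piece of $\overline\Omega$ disjoint from $A_m$. This piece meets $\partial\Omega$ in one component of $\partial\Omega\setminus A_m$, and every such component arises in this way. Remove from $\Omega$ the pieces which correspond to the components of $\Gamma\setminus A_m$, and call the remaining domain $\Omega'$. Its boundary consists of crosscuts, the set $\Go\cap\overline{A_m}$, a \emph{single} subarc of $\Gw\cup\Ga$, and a part of $\Gi$ which contains the segment from $(0,1)$ to $P'$. By \eqref{eq:Lh},
\[
0\leq\int_{\Omega'}\LL h=\int_{\partial\Omega'}\big((h-m)\,u\cdot n-\nu\partial_nh\big).
\]
On the crosscuts $h=m$ and $\partial_nh>0$, so they contribute negatively. On $\partial\Omega$, equation \eqref{eq:h} gives
\[
-\nu\partial_nh=\nu\omega\,\partial_n\psi+\nu^2\partial_\tau\omega .
\]
This vanishes on $\Ga\cup\Go$, and its $L^1(\Gi)$ norm is $O(\nu)$. On $\Gw$ it equals $\nu^2\partial_\tau\omega$, whose integral over a single arc is $O(\nu)$ by \eqref{eq:rough}. The part of $\Gi$ missing from $\partial\Omega'$ has length at most $\sigma\delta$, and $\sigma\max|h|=o(1)$. Therefore
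\[
0\leq-\int_{\Gi}(h-m)\,d\psi-\int_{\Go\cap A_m}(m-h)\,d\psi+o(\delta)=S(m)-\int_{\Gi}h\,d\psi+o(\delta),
\]
and the claim follows from Lemma~\ref{lem:entrance}.
\end{proof}

\subsection{A bound for the circulation}
Define $Y_m=\min\{m-h,m\}$ in $A_m$ and $Y_m=0$ elsewhere. This function is Lipschitz, with $\nabla Y_m=-\nabla h$ in $A_m\cap\{h>0\}$ and $\nabla Y_m=0$ almost everywhere else. Set
\[
A_m'=\{Y_m\geq m/2\}=A_m\cap\{h\leq m/2\}.
\]

\begin{lemma}
\label{lem:circ}
Let $\nu\leq m<m_0$ and $Y=Y_m$. Then
\begin{align}
\int_{A_m'}\omega\leq C,\qquad \int_{A_m}\frac{|\nabla Y|^2}{\omega+m}\leq Cm,\qquad \int_{A_m'}|\nabla Y|\leq C\sqrt m .
\label{eq:circ}
\end{align}
If also $2m<m_0$, and $\zeta\geq0$ is smooth and vanishes near $\Gi\cup\Go$, then
\begin{align}
\int_{A_m}\zeta\Big(Y\omega+\frac{|\nabla Y|^2}{2(\omega+m)}\Big)\leq-\int_\Omega Y\nabla\zeta\cdot\nabla\psi+Cm\int_\Omega\zeta+C\nu|\log\nu|\,\|\nabla\zeta\|_{L^\infty}.
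\label{eq:circ:loc}
\end{align}
\end{lemma}

\begin{proof}
Let $G=\log(1+\omega_+/m)$, so that $0\leq G\leq C|\log\nu|$. In $A_m$, where $\omega\geq0$, take the scalar product of \eqref{eq:h} with $-\nabla Y/(\omega+m)$. We obtain
\[
\frac{|\nabla Y|^2}{\omega+m}=\nabla Y\cdot\nabla\psi-\frac{m\,\nabla Y\cdot\nabla\psi}{\omega+m}+\nu\nabla Y\cdot\nabla^\perp G .
\]
The middle term is at most half of the left side plus $mV^2/2$. Multiply by any smooth $\zeta\geq0$ and use $\Delta\psi=\omega$. The left side of \eqref{eq:circ:loc} is then bounded by
\begin{align}
\int_{\partial\Omega}\zeta Y\partial_n\psi-\int_\Omega Y\nabla\zeta\cdot\nabla\psi+\frac{mV^2}2\int_\Omega\zeta+\nu\int_\Omega\zeta\,\nabla Y\cdot\nabla^\perp G .
\label{eq:circ:all}
\end{align}

First let $\zeta=1$. The last term equals $\nu\int_{\partial\Omega}Y\partial_\tau G$. Here $Y=0$ on $\Gw\cup\Ga$, while $G$ vanishes on $\Go$ and is monotone on $\Gi$. So this term is at most $Cm\nu|\log\nu|$, and \eqref{eq:circ:all} is at most $Cm$. This proves the first two bounds in \eqref{eq:circ}. The third follows from them by the Cauchy--Schwarz inequality.

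In the setting of \eqref{eq:circ:loc} there are no boundary terms, and the last term of \eqref{eq:circ:all} equals $-\nu\int_\Omega G\,\nabla^\perp\zeta\cdot\nabla Y$. Observe that
\begin{align}
A_m\subset A_{2m}'\qquad\mbox{and}\qquad\nabla Y_m=\nabla Y_{2m}\quad\mbox{in }A_m .
\label{eq:nest}
\end{align}
Hence $\int_\Omega|\nabla Y|\leq C$ by \eqref{eq:circ} at the level $2m$, and \eqref{eq:circ:loc} follows.
\end{proof}

\subsection{The width of the wake}
The bound on the circulation limits how far the head loss can spread across the streamlines.

\begin{lemma}
\label{lem:width}
For $\nu\leq m<m_0$ we have
\[
\Psi(m)\leq\Psi(m/2)\leq Cm^{-1/2}\big(\delta+\delta^{4/5}D^{1/5}\big).
\]
\end{lemma}

\begin{proof}
Let $t=\Psi(m/2)/2\leq Q/2$. We may assume that $t\geq C_1\delta m^{-1/2}$ for a large constant $C_1$, and in particular that $t\geq4\psi(P)$. Choose a smooth $\chi$ supported in $(t/2,t)$, with $0\leq\chi\leq1$, $|\chi'|\leq C/t$, and $\int\chi\geq t/4$. Choose a smooth $H$ equal to $1$ on $(-\infty,m/4]$ and to $0$ on $[m/2,\infty)$, with $m|H'|+m^2|H''|\leq C$.

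The function $H(h)\mathbf 1_{A_m}$ is of class $C^1$. Where $\chi(\psi)\neq0$, it equals $1$ on $\Gi$ by Lemma~\ref{lem:entrance}, and it equals $0$ on $\Go$ by the choice of $t$. The divergence theorem for $\chi(\psi)H(h)\mathbf 1_{A_m}u$, together with \eqref{eq:Lh}, yields
\[
\frac t4\leq\nu\Big|\int_{A_m}\chi(\psi)H'(h)\,\nabla\psi\cdot\nabla\omega\Big| .
\]
The integrand is supported in $A_m'\cap\{h>0\}$. For a number $k\geq m$ we decompose $\omega=\min\{\omega,k\}+(\omega-k)_+$.

The first part vanishes on $\partial\Omega$ wherever $\chi(\psi)\neq0$. Integrating by parts and using \eqref{eq:circ}, we bound its contribution by
\[
\nu\int_{A_m'}\min\{\omega,k\}\Big(|\chi'H'|V^2+|H'|\,\omega+|H''|\,V|\nabla Y_m|\Big)\leq C\nu\Big(\frac1{mt}+\frac k{m^{3/2}}\Big).
\]
For the second part we use the identity $\omega\nabla\psi\cdot\nabla\omega=-\nabla h\cdot\nabla\omega$, which follows from \eqref{eq:h}. On $\{\omega>k\}$ we have $2\omega^2\geq k(\omega+m)$. By \eqref{eq:circ}, and by \eqref{eq:cacc} with $N=0$, the contribution is at most
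\[
\frac{C\nu}m\Big(\int_{A_m\cap\{\omega>k\}}\frac{|\nabla Y_m|^2}{\omega^2}\Big)^{1/2}\|\nabla\omega\|_{L^2(\{\psi>t/2\})}\leq\frac C{mt}\Big(\frac{\nu mD}k\Big)^{1/2}.
\]
Consequently, with a constant $C_2$ independent of $C_1$,
\[
mt\leq C_2\Big(\frac\nu t+\frac{\nu k}{\sqrt m}+\frac1t\Big(\frac{\nu mD}k\Big)^{1/2}\Big).
\]
Take $C_1^2\geq4C_2$ and $k=m^{3/2}t/(4C_2\nu)$. This is allowed since $k\geq C_1m/(4C_2\delta)\geq m$. Each of the first two terms on the right is then at most $mt/4$. What remains is $t^{5/2}\leq C\nu D^{1/2}m^{-5/4}$, which gives the result.
\end{proof}

In the opposite direction, the width controls the dissipation.

\begin{lemma}
\label{lem:D}
For $0<m<m_0$ we have $D\leq C\Psi(m)+S(m)+C\nu$.
\end{lemma}

\begin{proof}
Let $t=\Psi(m)$. Since $D\leq1$, we may assume that $t$ is smaller than a fixed constant. By \eqref{eq:energy} and Lemma~\ref{lem:entrance}, it suffices to bound $\int_{\Go}h\,d\psi$. The arc $\{\psi>t\}$ contributes at most $S(m)$.

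If $t>0$, the arc $\Go\cap\{\psi\leq t\}$ lies in a disc of radius $Ct$ centered at $(R,0)$. Let $\zeta$ be a standard cutoff equal to $1$ on this disc and supported in its double. The function $\phi=\zeta\psi^E$ vanishes on $\partial\Omega\setminus\Go$, and the right side of \eqref{eq:trace} is at most $Ct$. We have $\partial_\tau\phi\,ds=d\psi$ on $\Go\cap\{\psi\leq t\}$, and $0\leq h<1$ on the rest of $\Go$. Therefore $\int_{\Go\cap\{\psi\leq t\}}h\,d\psi\leq Ct$.
\end{proof}

\subsection{The head loss is not recovered}

\begin{proposition}
\label{prop:head}
There is a constant $c_*>0$ such that $m_0\geq c_*$. Moreover, $D\leq C\delta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:contact} and \eqref{eq:S:cont}, every regular $m\in(\max\{m_0,\nu\},1)$ satisfies $mQ\geq\beta\delta/2$. Hence $m_0>\nu$.

Let $\nu\leq m<m_0$. We insert Lemma~\ref{lem:width} in \eqref{eq:S:Psi}, using $\Psi\leq Q$ on $(0,\nu)$, and get
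\[
S(m)\leq Cm^{1/2}\big(\delta+\delta^{4/5}D^{1/5}\big).
\]
Lemma~\ref{lem:D} now gives $D\leq Cm^{-1/2}(\delta+\delta^{4/5}D^{1/5})$. It follows that
\begin{align}
D\leq C\delta m^{-5/8},\qquad S(m)\leq C\delta m^{3/8},\qquad \nu\leq m<m_0 .
\label{eq:closed}
\end{align}
Suppose that $m_0<1$. For $\nu\leq m'<m_0<m<1$ with $m$ regular, Lemma~\ref{lem:contact}, \eqref{eq:S:cont}, and \eqref{eq:closed} imply
\[
\beta\delta/2\leq C\delta m_0^{3/8}+(m-m')Q .
\]
Letting $m$ and $m'$ tend to $m_0$, we find $m_0\geq c_*$. The bound for $D$ is \eqref{eq:closed} with $m=c_*/2$.
\end{proof}

In view of \eqref{eq:rough}, this proves (iii). From now on we fix $m=c_*/5$. The head drops by $m$ between the outer stream and the wall, and the next lemma shows that such a drop requires a speed bounded from below.

\begin{lemma}
\label{lem:nondeg}
Fix $\rho>0$ with $2\rho<\min\{1,R-1\}$. If $A_{m/4}$ meets $B_{\rho/4}$ and $\nu$ is small in terms of $\rho$, then
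\[
\rho\leq C\Big(\sup_{B_\rho\cap\Omega}|\psi|+\rho^2\Big),
\]
where $C$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
For $\lambda\in\{m,2m\}$ and a fixed $\zeta$, Young's inequality and \eqref{eq:circ:loc} give
\begin{align}
\int_{A_\lambda'}\zeta|\nabla Y_\lambda|\leq C\Big|\int_\Omega Y_\lambda\nabla\zeta\cdot\nabla\psi\Big|+C\int_\Omega\zeta+o(1).
\label{eq:TV}
\end{align}
First take $\lambda=2m$ and a standard cutoff between $B_\rho$ and $B_{2\rho}$. From $|u|\leq V$ and \eqref{eq:nest} we get $\int_{B_\rho\cap\Omega}|\nabla Y_m|\leq C\rho$.

Next take $\lambda=m$ and a standard cutoff $\zeta$ between $B_{\rho/2}$ and $B_\rho$. Since $Y_m=0$ on $\Gw\cup\Ga$,
\[
\Big|\int_\Omega Y_m\nabla\zeta\cdot\nabla\psi\Big|=\Big|\int_\Omega\psi\,\big(\nabla Y_m\cdot\nabla\zeta+Y_m\Delta\zeta\big)\Big|\leq C\sup_{B_\rho\cap\Omega}|\psi| .
\]
It remains to bound the left side of \eqref{eq:TV} from below. The connected set $A_{m/4}$ contains $P$ and meets $B_{\rho/4}$. Hence it meets every arc $\partial B_s\cap\overline\Omega$ with $\rho/4<s<\rho/2$. Along such an arc, $Y_m$ falls from at least $3m/4$ to $0$ at the wall. Its variation within $A_m'$ is thus at least $m/4$. Integrating in $s$, we see that the left side of \eqref{eq:TV} is at least $m\rho/16$.
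\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
The stream functions are uniformly Lipschitz. Pass to a subsequence along which $\psi\to\bar\psi$ uniformly. Then $\bar\psi=\psi^E$ on $\partial\Omega$.

\subsubsection{The outer stream}
Let $K\subset\PP$ be a compact connected set containing $(0,R)$, and fix $s>0$ such that $\bar\psi>5s$ on $K$. By \eqref{eq:Lh} and \eqref{eq:cacc},
\[
\int_{\{\psi>s\}}|u\cdot\nabla h|\leq Cs^{-1}\sqrt{\nu D}=o(1).
\]
The coarea formula provides regular values $a_1\in(s,2s)$ and $a_2\in(3s,4s)$ of $\psi$ such that the variation of $h$ along $\{\psi=a_i\}$ is $o(1)$. Each of these level sets meets $\partial\Omega$ at exactly two points, so it contains a streamline $\gamma_i$ from $[P,P']$ to $\Go$. By Lemma~\ref{lem:entrance}, we have $h=o(1)$ on $\gamma_i$, and thus $\gamma_i\subset A_{m/4}$. Call the side of $\gamma_i$ which contains $(0,R)$ the upper one. Then $K$ lies above $\gamma_2$, which lies above $\gamma_1$, while $\Gw\cup\Ga$ and the incoming layer lie below $\gamma_1$.

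We claim that $\omega=o(1)$ on $\gamma_2$. Let $k\neq0$ be a regular value of $\omega|_\Omega$ which is attained on $\gamma_2$. As in \eqref{eq:g}, the function $h+k\psi$ is strictly monotone along the level curve $\{\omega=k\}$ through that point. Hence this curve is not closed. It cannot approach $\partial\Omega$ above $\gamma_1$, since $\omega=0$ there. So it reaches $\gamma_1$ in both directions. Follow it in the direction in which $h+k\psi$ increases if $k>0$, and decreases if $k<0$. In either case we obtain
\[
|k|(a_2-a_1)\leq2\max_{\gamma_1\cup\gamma_2}|h|=o(1).
\]
Since $\omega$ vanishes at the ends of $\gamma_2$ and regular values are dense, the claim follows.

By the maximum principle for $\LL$, we have $\omega\to0$ uniformly on $K$. Thus $\bar\psi$ is harmonic in $\PP\cap\Omega$. On the boundary of this set either $\bar\psi=0$ or $\bar\psi=\psi^E$, and therefore
\begin{align}
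0<\bar\psi\leq\psi^E\leq C\rho^2\qquad\mbox{in }\PP\cap B_{2\rho}.
\label{eq:quadratic}
\end{align}

\subsubsection{The separated region}
Let $0<\eps<1/8$, and suppose that every point of $B_\rho\cap\Omega$ is within distance $\eps\rho$ of $\PP$. Then $\PP$ meets $B_{\rho/4}$, and we may take $K$ to meet it as well. The connected set $B_{\rho/4}\cap\overline\Omega$ has points on both sides of $\gamma_1$, so it meets $A_{m/4}$. Applying Lemma~\ref{lem:nondeg}, letting $\nu\to0$, and using \eqref{eq:quadratic}, we get
\[
\rho\leq C(\rho^2+\eps\rho).
\]
This is false when $\eps$ is a small constant and $\rho\leq\eps$. Hence, for these $\rho$, some disc of radius $\eps\rho$ centered in $B_\rho\cap\Omega$ misses $\PP$. As $\Omega$ is Lipschitz, it contains a disc of comparable radius inside $\Omega\cap B_{2\rho}$. Renaming $\rho$, we obtain (ii).

By (ii), there is a point outside $\PP$ at which $\psi^E\geq c'$, for a constant $c'>0$. The set $\{\psi^E\geq c'\}$ is connected and contains $(0,R)$, so $\bar\psi$ vanishes somewhere in it. Thus $\max|\bar\psi-\psi^E|\geq c'$. The Lipschitz bound and the Poincar\'e inequality give $\|\nabla\bar\psi-\nabla\psi^E\|_{L^1}\geq c$. Since the subsequence was arbitrary, (i) follows by weak lower semicontinuity.\qed

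\section{Existence and a priori bounds}
\label{sec:apriori}

\subsection{A lift of the boundary conditions}
Let $\vartheta(\theta)$ be smooth, equal to $1$ near $\pi/2$ and to $0$ near $0$. The function
\[
\Phi=\vartheta\Big(\psi^P+\kappa\delta\big(\eta-\tfrac12x^2\Delta\eta\big)\Big)+(1-\vartheta)\,\eta\,\psi^E
\]
satisfies \eqref{eq:BC:1}--\eqref{eq:BC:3}, and $|\nabla^j\Phi|\leq C_j\delta^{1-j}$ for $j\geq1$. Also $\|\nabla^2\Phi\|_{L^2}^2\leq C/\delta$. Let
\[
\mathcal H=\{\phi\in H^2(\Omega)\cap H^1_0(\Omega)\colon\partial_n\phi=0\mbox{ on }\Gw\}.
\]
Odd reflection in both coordinate axes extends the elements of $\mathcal H$ to $H^2$ functions on the annulus $\{1<r<R\}$. In particular, $\|\Delta\phi\|_{L^2}$ is an equivalent norm on $\mathcal H$. A weak solution is a function $\psi=\Phi+\varphi$, with $\varphi\in\mathcal H$, such that
\begin{align}
\nu\int_\Omega\Delta\varphi\,\Delta\phi=-\nu\int_\Omega\phi\,\Delta^2\Phi-\mu\int_\Omega\omega\,u\cdot\nabla\phi,\qquad\phi\in\mathcal H,
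\label{eq:weak}
\end{align}
holds with $\mu=1$.

\subsection{Existence and regularity}
We follow the method of Leray and Hopf, with $\nu$ fixed. The right side of \eqref{eq:weak} defines a compact map from $\mathcal H$ to its dual. By the Leray--Schauder theorem, it suffices to bound the solutions uniformly in $\mu\in[0,1]$.

Let $a(r)$ and $b(\theta)$ be Hopf cutoffs on $[1,R]$ and $[0,\pi/2]$. That is, they take values in $[0,1]$, vanish near the endpoints, equal $1$ at distance more than $\eps$ from them, and have derivatives bounded by $\eps$ divided by that distance. Put $\Phi_\eps=(1-ab)\Phi$ and test with $\phi=\psi-\Phi_\eps$, for which $u\cdot\nabla\phi=\nabla^\perp\Phi_\eps\cdot\nabla\phi$.

In this product, $a'$ multiplies $\partial_\theta\phi$, which vanishes at $r=1,R$. Likewise $b'$ multiplies $\partial_r\phi$, which vanishes at $\theta=0,\pi/2$. We use Hardy's inequality for these two terms, and the small support of $1-ab$ for the remaining one. This gives
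\[
\|u\cdot\nabla\phi\|_{L^2}\leq C\eps^{1/4}\|\Delta\phi\|_{L^2}.
\]
For $\eps$ small in terms of $\nu$, the required bound follows.

On the annulus, the reflection of a weak solution satisfies
\begin{align}
\Delta^2\varphi=\div F_1+F_2,\qquad |F_1|=\nu^{-1}|\omega u|,\qquad |F_2|\leq C\delta^{-3},
\label{eq:biharm}
\end{align}
with $\varphi=\partial_n\varphi=0$ at $r=1$ and $\varphi=\Delta\varphi=0$ at $r=R$. We apply the $L^q$ theory of the biharmonic operator~\cite{ADN}. Initially $F_1\in L^q$ for $q<2$, so $\varphi\in W^{3,q}$ for these $q$. Sobolev embedding then gives $F_1\in L^q$ and $\varphi\in W^{3,q}$ for all $q<\infty$. Finally, $\div F_1$ is the odd extension of $\nu^{-1}u\cdot\nabla\omega$, so $\varphi\in W^{4,q}$. Smoothness away from the corners follows by iteration. The pressure exists because $\Omega$ is simply connected.

\subsection{Proof of Lemma~\ref{lem:apriori}}

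\begin{proof}[Proof of \eqref{eq:trace} and of the pointwise bounds in \eqref{eq:rough}]
We have $|\nabla\varphi|\leq C$. The local $W^{3,q}$ estimate for \eqref{eq:biharm}, with $q>2$, rescaled to discs of small radius $\rho$, gives
\[
\|\nabla^2\varphi\|_{L^\infty}\leq C\big(\rho^{-1}+\rho\nu^{-1}\|\omega\|_{L^\infty}+\rho^2\delta^{-3}\big).
\]
Choosing $\rho$ to be a small multiple of $\nu$, we get $|\omega|\leq C/\nu$. The $W^{3,q}$ and $W^{4,q}$ estimates at the same scale then give $|\nabla\omega|\leq C/\nu^2$. By \eqref{eq:h}, we conclude that $|\nabla h|\leq C/\nu$.

Since $\omega\nabla\psi=\div(\nabla\psi\otimes\nabla\psi-\frac12|\nabla\psi|^2I)$ and $\nu|\omega|\leq C$, equation \eqref{eq:h} has the form $\nabla h=\div T$ with $|T|\leq C$. We insert this in
\[
\int_{\partial\Omega}h\,\partial_\tau\phi=\int_\Omega\nabla h\cdot\nabla^\perp\phi
\]
and integrate by parts, which proves \eqref{eq:trace}.

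Ne\v cas' inequality $\|h-\bar h\|_{L^q}\leq C_q\|\nabla h\|_{W^{-1,q}}$, where $\bar h$ is the mean of $h$, gives $\|h-\bar h\|_{L^q}\leq C_q$ for $1<q<\infty$. Averaging over discs of radius $\nu$ and using $|\nabla h|\leq C/\nu$, we find $|h-\bar h|\leq C_q\nu^{-2/q}$. Take $q=400$ and recall that $h(P)=0$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:cacc}]
Let $\chi$ vanish on $(-\infty,t/2]$ and equal $1$ on $[t,\infty)$, with $0\leq\chi\leq1$ and $|\chi'|\leq C/t$. Let $w=(\omega-N)_+-(-\omega-N)_+$. Multiply $\LL\omega=0$ by $\chi(\psi)^2w$, which vanishes on $\partial\Omega$. The transport term drops out, since $u\cdot\nabla\psi=0$. Therefore
\[
\int_\Omega\chi^2|\nabla w|^2\leq4\int_\Omega\chi'^2|u|^2w^2\leq\frac{CD}{\nu t^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the integral bounds in \eqref{eq:rough}]
Take the same $\chi$ with $t=\nu^{1/3}$. By \eqref{eq:Lh}, and by \eqref{eq:cacc} with $N=0$,
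\[
\int_{\partial\Omega}\chi(\psi)\,h\,u\cdot n=-\nu\int_\Omega\chi(\psi)\nabla\psi\cdot\nabla\omega\leq\frac{C\sqrt{\nu D}}t .
\]
The same boundary integral with $1-\chi$ in place of $\chi$ is at most $2t\max|h|$. So \eqref{eq:energy} gives $D\leq C\nu^{1/3-1/200}+C\nu^{1/6}\sqrt D$, and hence $D\leq\nu^{1/4}$. The last bound follows from $\|\nabla^2\psi\|_{L^2}\leq C(\|\omega\|_{L^2}+\|\nabla^2\Phi\|_{L^2})$.
\end{proof}

\section{The head loss at the entrance}
\label{sec:entrance}
On $\Gi$, equation \eqref{eq:h} reads
\begin{align}
\partial_yh=-\omega\,\partial_y\psi+\nu\,\partial_x\omega .
\label{eq:h:in}
\end{align}
The first term is given by the data. To prove Lemma~\ref{lem:entrance}, we show that the second is negligible, whatever the flow does downstream. Fix $z=(0,y_0)$ with $1+\sigma\delta\leq y_0\leq R-\sigma\delta$, and let $U_\rho$ be the right half of the disc of radius $\rho$ centered at $z$. Since $f''(0)>0$, condition \eqref{eq:BC:3} gives
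\[
u_1(z)\geq c\sigma,\qquad\psi(z)\geq c\sigma^2\delta .
\]

\subsection{The fluid keeps its direction near the entrance}
Let $\rho$ be a small constant multiple of $\sigma^2\delta$. Then $U_\rho\subset\Omega$ and $\psi>c\sigma^2\delta/2$ in $U_\rho$. We apply \eqref{eq:cacc} with $N=\max_{\Gi}\omega\leq C/\delta$. Since $D\leq\nu^{1/4}$,
\[
\|\nabla(|\omega|-N)_+\|_{L^2(U_\rho)}\leq C\sigma^{-2}\nu^{-7/8}\leq C\nu^{-9/10}.
\]
The function $(|\omega|-N)_+$ vanishes on $\Gi$. Integrating in polar coordinates about $z$, we find a semicircle of radius between $\rho/2$ and $\rho$ on which it is at most $C\nu^{-9/10}$. The maximum principle then gives $|\omega|\leq C/\rho_1$ in $U_{\rho_1}$, where $\rho_1=\nu^{9/10}<\rho/2$.

In $U_{\rho_1}$, the function $\psi(x,y)-\psi(0,y)$ is bounded by $V\rho_1$, has Laplacian bounded by $C/\rho_1$, and vanishes at $x=0$. The $C^{1,1/2}$ estimate for the Poisson equation yields $|u-u(z)|\leq C(d/\rho_1)^{1/2}$ in $U_d$, for $d\leq\rho_1/2$. We choose $d=\nu^{93/100}$, for which $(d/\rho_1)^{1/2}=\sigma^{3/2}$. Then
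\[
u_1\geq\alpha:=c\sigma/2\qquad\mbox{in }U_d .
\]

\subsection{A barrier}
Let $k=2V/\alpha$ and $s_\pm=\max\{kx\pm(y-y_0),0\}$, and define
\[
E=(s_+/d)^j+(s_-/d)^j,\qquad j=121 .
\]
Then $E\geq1$ on the curved part of $\partial U_d$, while $E$ and $\nabla E$ vanish at $z$. Where $s_\pm>0$, we have $u\cdot\nabla s_\pm\geq1$ and $|\nabla s_\pm|^2\leq2k^2$. Since $\nu k^2/d\leq C\nu^{1/20}$,
\[
\LL E\geq\sum_\pm\frac{js_\pm^{j-2}}{d^j}\big(s_\pm-2j\nu k^2\big)\geq-\frac Cd\Big(\frac{\nu k^2}d\Big)^{j-1}\geq-\nu^4 .
\]

The function $w=\omega(x,y)-\omega(0,y)$ vanishes at $x=0$ and obeys $|w|\leq\nu^{-2}$. By \eqref{eq:BC:3}, it satisfies $|\LL w|\leq M$ in $U_d$, where $M=C/\nu$ in general and $M=0$ if $z\in[P,P']$. The comparison principle gives
\[
|w|\leq\nu^{-2}E+(M+\nu^2)\,x/\alpha\qquad\mbox{in }U_d .
\]
It follows that
\begin{align}
\nu|\partial_x\omega(z)|\leq C\nu(M+\nu^2)/\sigma .
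\label{eq:flux}
\end{align}

\subsection{Proof of Lemma~\ref{lem:entrance}}
On $[P,P']$ we have $\omega=0$ and $M=0$. Thus \eqref{eq:h:in} and \eqref{eq:flux} give $|h|\leq C\nu^3/\sigma\leq\nu^2$.

The segment from $(0,1+\sigma\delta)$ to $P$ has length $O(\delta)$, so the last term of \eqref{eq:h:in} contributes $O(\delta/\sigma)=o(1)$ to $h$ there. On this segment $\psi=\psi^P$ and $|u^E|^2=4+O(\delta)$. Integrating \eqref{eq:h:in} from $P$, we obtain
\[
h=2\big(1-f'(s)^2\big)+o(1),\qquad d\psi=\delta f'(s)\,ds,\qquad s=\psi^E/\delta ,
\]
uniformly on the segment. Its contribution to $\int_{\Gi}h\,d\psi$ is therefore $(\beta+o(1))\delta$. The segment $[P,P']$ contributes $O(\nu^2)$. The two remaining segments have length $\sigma\delta$, and by \eqref{eq:rough} they contribute $O(\sigma\delta\nu^{-1/200})=o(\delta)$.\qed

\end{document}
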